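\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\TV}{{\rm TV}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Optimal Rate of Convergence in the Weak Invariance Principle for Deterministic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal Prokhorov rate in the weak invariance principle for H\"older observables, scalar or vector-valued, of nonuniformly expanding/hyperbolic maps. For return times with exponential tails (Axiom~A diffeomorphisms, dispersing billiards, H\'enon-like attractors), the distance to Brownian motion is of exact order $n^{-1/2}\log n$ whenever the limit is nonzero. For return times in $L^p$, $p>2$, it is $o(n^{-(p-2)/(2p+2)})$, and intermittent maps show that the exponent is sharp. For exponential tails we also prove the almost sure invariance principle with error $O(\log n)$, as conjectured by Cuny, Dedecker, Korepanov and Merlev\`ede.
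\end{abstract}

\section{Introduction}

Birkhoff sums of H\"older observables satisfy the weak invariance principle (WIP) for a wide range of chaotic maps, in particular for those modelled by Young towers~\cite{Young98,Young99} with square integrable return time. Antoniou and Melbourne~\cite{AM} gave the first rates of convergence. For return times in $L^p$, $p>2$, they showed that the Prokhorov distance $\pi_1(W_n,W)$ between the rescaled Birkhoff sums and the limiting Brownian motion is $O(n^{-(p-2)/(4p)})$. Wasserstein versions and extensions to flows and vector-valued observables followed~\cite{DMR,FV,LiuWang,MW,Paviato}, all with exponent at most $\frac14$; see the discussion in~\cite{FVW}. For independent random variables more is true. The rate is $n^{-(p-2)/(2p+2)}$ under a $p$th moment~\cite{Borovkov,Sakhanenko}, and $n^{-1/2}\log n$ under an exponential moment, by the theorem of Koml\'os, Major and Tusn\'ady (KMT)~\cite{KMT}.

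In this paper we show that dynamical systems attain the rates of the independent case, and no better. If the return time has exponential tails, then
\[
\pi_1(W_n,W)\asymp n^{-1/2}\log n
\]
for every H\"older observable with nonzero limiting variance. Under the hypothesis of~\cite{AM}, the rate is $o(n^{-(p-2)/(2p+2)})$. Both upper bounds are cases of one theorem, which is sharp for every tail that it covers.

As an illustration, take the intermittent map~\cite{LSV}
\begin{equation}\label{eq:LSV}
T:[0,1]\to[0,1],\qquad T(x)=\begin{cases}x(1+2^\gamma x^\gamma)&x<\frac12\\ 2x-1&x\ge\frac12\end{cases},
\end{equation}
with $\gamma\in(0,\frac12)$. The exponent in~\cite{AM} is any number below $\frac14(1-2\gamma)$. We show that $\pi_1(W_n,W)\asymp n^{-(1-2\gamma)/(2+2\gamma)}$ for every mean zero H\"older observable $v$ with $v(0)\ne0$.

The method also applies to the almost sure invariance principle (ASIP). For tails $O(e^{-\kappa t^\beta})$ and scalar observables, Cuny, Dedecker, Korepanov and Merlev\`ede~\cite{CDKM2} proved the ASIP with error $O((\log n)^{1+1/\beta})$. They conjectured the error $O(\log n)$ for the doubling map, and more generally when $\beta=1$. We obtain $O((\log n)^{1/\beta})$ in every dimension, which proves the conjecture.

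\begin{rmk}
(a) The closest earlier results are~\cite{CDKM2} and the recent work of Li and Wu~\cite{LiWu}. For exponential tails and vector-valued observables, Li and Wu obtain the ASIP with error $o(n^\eps)$ and Wasserstein rates $n^{-1/2+\eps}$ for all $\eps>0$. For return times in $L^p$, the ASIP holds with error $o(n^{1/p})$ by~\cite{CDKM1} (scalar case, building on~\cite{BLW,Korepanov}) and~\cite{LiWu}. An almost sure bound does not by itself give a Prokhorov rate, though our upper bound for polynomial tails may well be within reach of those methods. Among stationary dependent sequences, the error $O(\log n)$ was known for geometrically ergodic Markov chains~\cite{MR} and for cumulative processes~\cite{BS}. These have a regeneration structure that H\"older observables lack.

(b) Our proof has two new steps. First, Gaussian noise is added to the partial sums, rather than to the increments, so that it does not accumulate. The result is close in total variation to a process built from independent blocks. Second, these blocks are deformed into Gaussian ones, and a dyadic decomposition bounds the speed of the deformation.

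Several ideas come from elsewhere. Smoothing combined with spectral information is used for the ASIP by Gou\"ezel~\cite{Gouezel10}, and couplings for smooth, almost Gaussian summands are studied in~\cite{GZ}. Dyadic scales go back to~\cite{KMT}, and Stein-type integration by parts is used for strong embeddings by Chatterjee~\cite{Chatterjee}. The deformation is in the spirit of~\cite{BB}, and the decomposition is a form of Bony's paraproduct~\cite{Bony}. The passage from induced time to real time follows~\cite{MR}, in the first passage form that appears in~\cite[Theorem~2.15]{LiWu}.
\end{rmk}

Section~\ref{sec:main} contains the precise statements. Section~\ref{sec:KMT} proves a KMT theorem under a spectral hypothesis. From it we derive the upper bounds in Section~\ref{sec:WIP} and the ASIP in Section~\ref{sec:ASIP}. Lower bounds are proved in Section~\ref{sec:lower}. Sections~\ref{sec:NUH} and~\ref{sec:ex} treat nonuniformly hyperbolic maps and examples.

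\paragraph{Notation}
The letters $C,c$ stand for positive constants that may change between occurrences, and $a_n\asymp b_n$ means $cb_n\le a_n\le Cb_n$ for large $n$. We write $|\cdot|_q$ for the $L^q$ norm and $\|v\|_\eta=|v|_\infty+|v|_\eta$ for the norm on the H\"older space $C^\eta$. On $\C^d$, the norm $|z|$ is Euclidean and $z\cdot w=\sum z_jw_j$ is bilinear. Couplings are composed by the gluing lemma, and probability spaces are enlarged by independent uniform variables, without further comment.

\section{Statement of the main results}\label{sec:main}

The setting is that of~\cite{AM}. The map $T$ acts on a bounded metric space $(\Lambda,d_\Lambda)$ and is nonsingular and ergodic for a Borel probability measure $\rho$. We are given a set $Y$ with $\rho(Y)>0$, an at most countable partition $\alpha$ of $Y$, and an integrable return time $\tau:Y\to\Z^+$, constant on each $a\in\alpha$, such that $F=T^\tau$ maps $Y$ to itself. We call $T$ \emph{nonuniformly expanding} if, for some $\lambda>1$, $\eta\in(0,1]$, $C>0$, and all $a\in\alpha$, $y,y'\in a$:
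\begin{itemize}
\item[(i)] $F:a\to Y$ is a measure-theoretic bijection;
\item[(ii)] $d_\Lambda(Fy,Fy')\ge\lambda d_\Lambda(y,y')$;
\item[(iii)] the logarithms of $d\rho|_Y/d\rho|_Y\circ F$ at $y$ and $y'$ differ by at most $Cd_\Lambda(Fy,Fy')^\eta$;
\item[(iv)] $d_\Lambda(T^\ell y,T^\ell y')\le Cd_\Lambda(Fy,Fy')$ for $0\le\ell<\tau(a)$.
\end{itemize}
It has \emph{order $p$} if $\tau\in L^p$. Let $\nu$ and $\mu$ be the absolutely continuous invariant probability measures for $F$ and $T$. The density $d\nu/d\rho$ is bounded above and below on $Y$. Put $\bar\tau=\int\tau\,d\nu$.

Throughout, $v:\Lambda\to\R^d$ is H\"older and $\int v\,d\mu=0$. Decreasing $\eta$, we may assume $v\in C^\eta$. Set $v_k=\sum_{j<k}v\circ T^j$ and $V=\sum_{\ell<\tau}v\circ T^\ell:Y\to\R^d$. On $(\Lambda,\mu)$, let $W_n\in C([0,1],\R^d)$ be the piecewise linear process with $W_n(k/n)=n^{-1/2}v_k$. When $\tau\in L^2$, it converges weakly to a Brownian motion $W$ with a possibly singular covariance $\Sigma$ (see~\cite{KKM}). The Prokhorov distance $\pi_1(X,X')$ is the infimum of those $\eps>0$ for which $\P(X\in A)\le\P(X'\in A^\eps)+\eps$ for every closed set $A$. Here $A^\eps$ is the $\eps$-neighbourhood of $A$ in the supremum norm.

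\subsection{Rates in the WIP}

\begin{defn}
A nondecreasing function $\psi:[1,\infty)\to(0,\infty)$ is \emph{admissible} if $\psi(t)/t$ is nonincreasing and, for some $p>2$, the function $t^pe^{-\psi(t)}$ is nonincreasing for large $t$. We say that $T$ has \emph{tails $\psi$} if $\psi$ is admissible and $\nu(\tau>t)=O(e^{-\psi(t)})$. For large $n$, define $R_n$ by
\[
ne^{-\psi(R_n)}=R_nn^{-1/2}.
\]
\end{defn}

Admissible functions are continuous, so $R_n$ is well defined. The main examples are $\psi(t)=p\log(et)$ with $p>2$, for which $R_n\asymp n^{3/(2p+2)}$, and $\psi(t)=\kappa t^\beta$ with $\kappa>0$, $\beta\in(0,1]$, for which $R_n\asymp(\log n)^{1/\beta}$.

\begin{thm}\label{thm:upper}
Let $T$ be nonuniformly expanding.
\begin{itemize}
\item[(a)] If $T$ has tails $\psi$, then $\pi_1(W_n,W)=O(R_nn^{-1/2})$. In particular, exponential tails give $\pi_1(W_n,W)=O(n^{-1/2}\log n)$.
\item[(b)] If $T$ has order $p>2$, then $\pi_1(W_n,W)=o(n^{-(p-2)/(2p+2)})$.
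\end{itemize}
\end{thm}

\begin{thm}\label{thm:lower}
Let $T$ be nonuniformly expanding with tails $\psi$.
\begin{itemize}
\item[(a)] If $\Sigma\ne0$, then $\pi_1(W_n,W)\ge cn^{-1/2}\log n$ for large $n$.
\item[(b)] If $\nu(\tau>t)\asymp e^{-\psi(t)}$, and there are $b,t_0>0$ with $|V|\ge b\tau$ on $\{\tau>t_0\}$, then $\pi_1(W_n,W)\asymp R_nn^{-1/2}$.
\end{itemize}
\end{thm}

In Section~\ref{sec:ex} we see that the hypotheses of Theorem~\ref{thm:lower}(b) can be met for every admissible $\psi$.

\subsection{Strong approximation}

Theorem~\ref{thm:upper} is a consequence of the following inequality, in which $W$ is defined on $[0,\infty)$.

\begin{thm}\label{thm:coupling}
Let $T$ be nonuniformly expanding with tails $\psi$. There is a constant $C$ such that, for all $n\ge2$ and $R\ge1$ with $\psi(R)\ge\log n$, the process $(v_k)$ can be coupled with $W$ so that
\[
\P\Big(\max_{k\le n}|v_k-W(k)|>CR\Big)\le C\big(n\,\nu(\tau>R)+n^{-1}\big).
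\]
\end{thm}

\begin{thm}\label{thm:ASIP}
Let $T$ be nonuniformly expanding with $\nu(\tau>t)=O(e^{-\kappa t^\beta})$, where $\kappa>0$ and $\beta\in(0,1]$. Then $(v_n)$ can be coupled with $W$ so that $v_n=W(n)+O((\log n)^{1/\beta})$ almost surely.
\end{thm}

\begin{rmk}
In the setting of Theorem~\ref{thm:ASIP}, the Wasserstein distance of any finite order between $W_n$ and $W$ is also $O(n^{-1/2}(\log n)^{1/\beta})$. To see this, use Theorem~\ref{thm:coupling} with $n^A$ in place of $n$ and $\psi(R)=3A\log n$, for $A$ large. On the exceptional set, which has probability $O(n^{-A})$, use $|v_k|\le n|v|_\infty$ and the Cauchy--Schwarz inequality.
\end{rmk}

\section{Gaussian approximation under a spectral hypothesis}\label{sec:KMT}

In this section, $F$ is any measure-preserving map of a probability space $(Y,\nu)$, with transfer operator $L$. Let $\cB\subset L^1(\nu)$ be a complex Banach space with $|u|_1\le\|u\|$. Given $U:Y\to\R^d$ and $\delta\in(0,1]$, write
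\[
U_k=\sum_{j<k}U\circ F^j,\qquad L_zu=L(e^{\delta z\cdot U}u).
\]
We say that $H(K,\eps,\delta)$ holds if, for $z\in\C^d$ with $|z|<6$, the operator $L_z$ acts on $\cB$ and
\[
L_z^ku=e^{k\delta^2(\frac12z\cdot z+r(z))}\ell_z(u)h_z+Q_{k,z}u\qquad(k\ge1).
\]
Here $r(z)\in\C$, $h_z\in\cB$, $\ell_z\in\cB^*$ and the operators $Q_{k,z}$ are required to be analytic in $z$ and to satisfy:
\begin{itemize}
\item[(H1)] $|r(z)|\le\eps|z|^2$, $r(z)=O(|z|^3)$ as $z\to0$, and $r$ is real on $\R^d$;
\item[(H2)] $h_0=1$, $\ell_0(u)=\int u\,d\nu$, $\ell_z(h_z)=1$, $|\ell_z(h_w)-1|\le\frac12$, and $\ell_z(h_w)$ is real for real $w,z$;
\item[(H3)] $\|h_z\|\le K$, $\|\ell_z\|\le K$ and $\|Q_{k,z}\|\le Ke^{-k/K}$.
\end{itemize}

\begin{thm}\label{thm:KMT}
There is $\eps_0=\eps_0(d)\in(0,\frac18]$, and for each $K\ge1$ a constant $C=C(d,K)$, with the following property. Suppose that $H(K,\eps_0,\delta)$ holds and that $u\in\cB$ is a probability density with $\|u\|\le K$. Then for each $n\ge2$, the process $(U_k)$ on $(Y,u\,d\nu)$ can be coupled with a standard Brownian motion $B$ so that
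\[
\P\Big(\max_{k\le n}|U_k-B(k)|>C\delta^{-1}\log n\Big)\le Cn^{-1}.
\]
\end{thm}

The constants in this section depend only on $d$ and $K$. Uniformity in $\delta$ is what will allow us to treat all tails at once. Fix $n$ and define
\[
N=2^J\in[n,2n),\qquad m=\lceil C_0\delta^{-2}\log n\rceil,\qquad M=m\delta^2,
\]
where $J$ is an integer and $C_0$ is a large constant. Then $C_0\log n\le M\le C_0\log n+1$ and $M\le m$. A quantity is \emph{negligible} if it is bounded by $Ce^{-cM}$, with $C,c$ independent of $C_0$. For $C_0$ large, a negligible quantity stays negligible when multiplied by a fixed power of $M$ or $N$, and is $O(n^{-1})$. We use this a bounded number of times.

Give $(\R^d)^N$ the norm $\|x\|_{\max}=\max_{k\le N}|x_1+\dots+x_k|$. Two random elements of this space are \emph{close} if they can be coupled so that their distance is at most $CM$ outside an event of negligible probability. We study the block sums
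\[
\xi_j=\delta(U_{jm}-U_{(j-1)m}).
\]

\subsection{A positivity lemma}

A \emph{cutoff} on $\R^D$ is a smooth even function with values in $[0,1]$ that equals $1$ for $|t|\le1$ and $0$ for $|t|\ge3$. Our Fourier convention is $\hat q(t)=\int e^{it\cdot x}q(x)\,dx$.

\begin{lemma}\label{lem:pos}
There is $\eps=\eps(D)>0$ with the following property. Let $\Phi(z)=\frac12z\cdot\Gamma z+r(z)$, where $\Gamma$ is real symmetric with $\frac14I\le\Gamma\le3I$. Suppose that $r$ and $\omega$ are analytic on $\{|z|<5\}\subset\C^D$ and real on $\R^D$, with $|r(z)|\le\eps|z|^2$ and $|\omega-1|\le\frac12$. Let $\chi$ be a cutoff, let $M\ge1$, and define $q$ by
\[
\hat q(t)=\chi(t)\omega(it)e^{M\Phi(it)}.
\]
Then there is a function $\bar q\ge0$, supported in $\{|x|\le M\}$, with $|q-\bar q|_1\le Ce^{-cM}$. The constants depend only on $D$ and $\chi$. If $\omega(0)=1$, then $\bar q$ can be taken to be a probability density.
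\end{lemma}

\begin{proof}
We may assume that $M$ is large. The function $q$ is real, by symmetry. Choose $\eps$ so that Cauchy's estimates give $\|\nabla^2r(z)\|\le\frac18$ for $|z|\le4$. By Taylor's formula, for real $|\theta|\le\frac18$ and $|t|\le3$,
\begin{equation}\label{eq:Taylor}
\Re\Phi(\theta+it)\le\Phi(\theta)-\tfrac1{16}|t|^2,\quad \Phi(\theta)\le2|\theta|^2,\quad \theta\cdot\nabla\Phi(\theta)\ge\tfrac18|\theta|^2.
\end{equation}
Fix $x$, put $f(z)=\omega(z)e^{M\Phi(z)-z\cdot x}$, and let $I(\theta)=\int\chi(t)f(\theta+it)\,dt$. Thus $I(0)=(2\pi)^Dq(x)$. Analyticity and integration by parts give
\[
\frac{d}{ds}I(s\theta)=i\int\theta\cdot\nabla\chi(t)\,f(s\theta+it)\,dt.
\]
Only $|t|\ge1$ contributes. Hence, by~\eqref{eq:Taylor},
\begin{equation}\label{eq:shift}
|I(\theta)-I(0)|\le Ce^{-M/32}\quad\text{if $|\theta|\le\tfrac18$ and $\theta\cdot x\ge0$.}
\end{equation}

Suppose that $|x|\le M/100$. By~\eqref{eq:Taylor}, the minimum of $M\Phi(\theta)-\theta\cdot x$ over $|\theta|\le\frac18$ is attained at an interior point $\theta$. There $x=M\nabla\Phi(\theta)$, so $\theta\cdot x\ge0$. Substitute $t=M^{-1/2}t'$ in $I(\theta)$. The exponent $M\{\Phi(\theta+it)-\Phi(\theta)\}-it\cdot x$ equals $-\frac12t'\cdot\nabla^2\Phi(\theta)t'+O(M^{-1/2}|t'|^3)$, and its real part is at most $-\frac1{16}|t'|^2$. Therefore, uniformly in $x$,
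\[
I(\theta)=e^{M\Phi(\theta)-\theta\cdot x}M^{-D/2}\Big\{\frac{(2\pi)^{D/2}\omega(\theta)}{(\det\nabla^2\Phi(\theta))^{1/2}}+O(M^{-1/2})\Big\}.
\]
This has positive real part, so $q(x)\ge-Ce^{-M/32}$ by~\eqref{eq:shift}.

Suppose that $|x|>M/100$, and take $\theta=x/(400|x|)$. Then $2M|\theta|^2-\theta\cdot x\le-cM$, so $|q(x)|\le Ce^{-cM}$ by~\eqref{eq:Taylor} and~\eqref{eq:shift}. Integration by parts also gives $|q(x)|\le CM^{D+1}|x|^{-D-1}$. Interpolating between these bounds, we get $\int_{|x|>M/100}|q|\le Ce^{-cM}$.

Now take $\bar q=\max\{q,0\}1_{\{|x|\le M/100\}}$. Since $\int q=\omega(0)$, we can normalize $\bar q$ when $\omega(0)=1$.
\end{proof}

We choose $\eps_0\le\frac18$ so that the lemma applies for $D=d$ and $D=2d$. We also fix a cutoff $\chi$ on $\R^d$ that vanishes for $|t|\ge2$.

\subsection{Passing to independent blocks}

If $f$ is the Fourier transform of a finite complex measure on $\R^D$, let $\|f\|_\TV$ be the total variation norm of that measure. We use the same notation for $f:\R^D\to L^1(\nu)$ when there is a finite complex measure $\sigma$ on $\R^D\times Y$ with
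\[
\int_Af(t)\,d\nu=\int_{\R^D\times A}e^{it\cdot x}\,d\sigma(x,y)\quad\text{for all $t$ and all measurable $A\subset Y$.}
\]
In both cases, Fourier inversion shows that for Schwartz functions $f$,
\begin{equation}\label{eq:TV}
\|f\|_\TV\le C\sum_{|k|\le D+1}\int|\partial^kf(t)|\,dt,
\end{equation}
where the $L^1(\nu)$ norm is used on the right in the second case. Also $\|f_1f_2\|_\TV\le\|f_1\|_\TV\|f_2\|_\TV$ for scalar $f_1$.

Write $\cL_t=L_{it}^m$ for $t\in\R^d$. This is defined on $L^1(\nu)$ for all real $t$. The norm $\|\cdot\|_\TV$ is not increased by a linear substitution in the variables, by integration over $Y$, or by the operation $f(t_1,\dots,t_N)\mapsto\cL_{t_j}f(t_1,\dots,t_N)$. Indeed, each of these pushes the measure forward. In the last case, the map adds $\xi_1(y)$ to $x_j$ and sends $y$ to $F^my$.

For $s\in[0,1]$, define $q_s$ on $\R^d$ by
\begin{equation}\label{eq:qs}
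\hat q_s(t)=\chi(t)^2\exp M\big(-\tfrac14|t|^2+s\,r(it)\big).
\end{equation}
Let $\bar q_s$ be the probability density provided by Lemma~\ref{lem:pos}. Let $G=(G_1,\dots,G_N)$ have independent $N(0,\frac12MI)$ entries. Let $X^s\in(\R^d)^N$ be independent of $G$, with independent entries of density $\bar q_s$.

\begin{prop}\label{prop:indep}
The vector $(\xi_1,\dots,\xi_N)$ on $(Y,\nu)$ is close to $X^1+G$.
\end{prop}

\begin{proof}
Let $G_0',\dots,G_N'$ be independent $N(0,MI)$ vectors, independent of the $\xi_j$, and put $\xi_j'=\xi_j+G_j'-G_{j-1}'$. The noise telescopes and $\P(\max_j|G_j'|>M)$ is negligible, so $\xi'$ is close to $\xi$. Write $g(t)=e^{-M|t|^2/2}$ and $t_0=t_{N+1}=0$. The characteristic function of $\xi'$ is
\begin{equation}\label{eq:cf}
\prod_{k=0}^Ng(t_k-t_{k+1})\int\cL_{t_N}\cdots\cL_{t_1}1\,d\nu.
\end{equation}
Put $\Psi(z)=\frac14z\cdot z+r(z)$, so that $\Re\Psi(it)\le-\frac18|t|^2$. For $s,t\in\R^d$, define
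\begin{align*}
E(t)&=\chi(t)e^{M\Psi(it)/2}h_{it},\\
\phi(s,t)&=\chi(s)\chi(t)\,\ell_{it}(h_{is})\,e^{M(\Psi(is)+\Psi(it))/2}g(s-t).
\end{align*}
Lemma~\ref{lem:pos} applies to $\phi$, with $D=2d$, $\omega(w,z)=\ell_z(h_w)$ and
\[
\Phi(w,z)=\tfrac12\Psi(w)+\tfrac12\Psi(z)+\tfrac12(w-z)\cdot(w-z).
\]
Here the eigenvalues of $\Gamma$ are $\frac14$ and $\frac94$. Hence there is a random vector $(\zeta,\zeta')$, with $|\zeta|,|\zeta'|\le M$, whose characteristic function $\bar\phi$ makes $\|\phi-\bar\phi\|_\TV$ negligible.

The spectral decomposition of $\cL_t$, used on the support of $\chi$, gives
\begin{align*}
g(s-t)\cL_tE(s)={}&\phi(s,t)g(t)^{1/2}E(t)+\chi(t)^2g(s-t)Q_{m,it}E(s)\\
&+\cL_t\big\{(1-\chi(t)^2)g(s-t)E(s)\big\}.
\end{align*}
The second term on the right has negligible $\TV$ norm, by~\eqref{eq:TV}, (H3), Cauchy's estimates and $m\ge M$. The function in braces is supported in $\{|s|\le2,\ |t|\ge1\}$, where $|s|^2+|s-t|^2\ge\frac12$. Its derivatives of order at most $2d+1$ are bounded by $CM^C(1+|t|)^Ce^{-M(|s|^2+|s-t|^2)/16}$. So it has negligible $\TV$ norm, and this remains true after applying $\cL_t$. Since $\|E\|_\TV\le CM^{d+1}$, we conclude that
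\begin{equation}\label{eq:step}
\big\|g(s-t)\cL_tE(s)-\bar\phi(s,t)g(t)^{1/2}E(t)\big\|_\TV\quad\text{is negligible.}
\end{equation}

For $0\le j\le N$, let $P_j=\prod_{k=1}^j\bar\phi(t_{k-1},t_k)g(t_k)^{1/2}$. This is a characteristic function. Define
\[
H_j=P_j\prod_{k=j}^Ng(t_k-t_{k+1})\int\cL_{t_N}\cdots\cL_{t_{j+1}}E(t_j)\,d\nu.
\]
Since $E(0)=1$, the function $H_0$ is~\eqref{eq:cf}. Also $H_N=P_N\,\phi(t_N,0)$. The difference $H_j-H_{j+1}$ is obtained from the function in~\eqref{eq:step}, evaluated at $(t_j,t_{j+1})$, by operations that do not increase the norm. Summing over $j$, we find that $\|H_0-P_N\,\bar\phi(t_N,0)\|_\TV$ is negligible.

Now $P_N\,\bar\phi(t_N,0)$ is the characteristic function of $(\zeta_j+\zeta_{j-1}'+G_j)_{1\le j\le N}$, where the $(\zeta_j,\zeta_j')$, $0\le j\le N$, are independent copies of $(\zeta,\zeta')$, independent of $G$. This vector is within distance $2M$ of $(\zeta_j+\zeta_j'+G_j)_{1\le j\le N}$. Finally, $\zeta+\zeta'$ has characteristic function $\bar\phi(t,t)$, while $\phi(t,t)=\hat q_1(t)$. So the law of $(\zeta_j+\zeta_j')_{1\le j\le N}$ differs from that of $X^1$ by a negligible amount in total variation.
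\end{proof}

\subsection{Passing to Gaussian blocks}

For a bounded Lipschitz function $f:(\R^d)^N\to\R$, set $\tilde f(x)=\E f(x+G)$. Also set $|\nabla f|=\sup\{|\partial_wf|:\|w\|_{\max}\le1\}$, which is defined almost everywhere. For $a=(a_1,a_2,a_3)\in\{1,\dots,d\}^3$, let $\partial_{j,a}$ be the third derivative with respect to the coordinates $a_1,a_2,a_3$ of $x_j$. The next lemma bounds a sum of $N$ such derivatives at a cost of order $\log N$.

\begin{lemma}\label{lem:para}
There is a function $\Xi\ge0$ of $G$, with $\E(\Xi-M)_+$ negligible, such that for all such $f$, all $x$ and all numbers $|b_{j,a}|\le1$,
\[
\Big|M\sum_{j,a}b_{j,a}\,\partial_{j,a}\tilde f(x)\Big|\le C\,\E\big[(M+\Xi)\,|\nabla f|(x+G)\big].
\]
\end{lemma}

\begin{proof}
For $0\le l\le J$, let $I_l(j)$ be the dyadic block of $2^l$ indices that contains $j$. For $l<J$, put $I_l'(j)=I_{l+1}(j)\setminus I_l(j)$. For a set $I$ of indices, $\gamma_I=(\frac12M|I|)^{-1/2}\sum_{k\in I}G_k$ is a standard Gaussian vector.

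Fix $j$ and $a$. For $i=1,2,3$, let $e_i^l\in(\R^d)^N$ have entries equal to $2^{-l}$ times the $a_i$th basis vector on $I_l(j)$, and zero elsewhere. Put $e_i^{J+1}=0$ and $w_i^l=e_i^l-e_i^{l+1}$. Then
\[
e_1^0\otimes e_2^0\otimes e_3^0=\sum_{l=0}^J\big(w_1^l\otimes e_2^l\otimes e_3^l+e_1^{l+1}\otimes w_2^l\otimes e_3^l+e_1^{l+1}\otimes e_2^{l+1}\otimes w_3^l\big).
\]
So $\partial_{j,a}\tilde f$ is a sum over $l$ of three terms $\partial_w\partial_e\partial_{e'}\tilde f$, where $w$ is one of the $w_i^l$, and $e,e'$ are among the $e_i^l,e_i^{l+1}$. Gaussian integration by parts in the directions $e$ and $e'$ gives
\[
\partial_w\partial_e\partial_{e'}\tilde f(x)=\E[H\,\partial_wf(x+G)],\qquad H=\frac4{M^2}\langle e,G\rangle\langle e',G\rangle-\frac2M\langle e,e'\rangle.
\]
Moreover,
\[
M|H|\le C2^{-l}\big(1+|\gamma_{I_l(j)}|^2+|\gamma_{I_{l+1}(j)}|^2\big),
\]
with the last term omitted when $l=J$. Hence the sum in the lemma equals $\E[\nabla f(x+G)\cdot\Theta]$, where $\Theta$ is the sum of the vectors $Mb_{j,a}Hw$ over $j$, $a$, $l$ and the three terms.

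We estimate the $k$th partial sum of $\Theta$. All partial sums of $w$ have norm at most $1$. If $l<J$, then $w$ is supported on $I_{l+1}(j)$ and its entries sum to zero. Its $k$th partial sum therefore vanishes unless $j\in I_{l+1}(k)$, in which case $I_l(j)$ is $I_l(k)$ or $I_l'(k)$. Thus at most $2^{l+1}$ values of $j$ contribute at each level $l\le J$, and
\[
|\Theta_1+\dots+\Theta_k|\le C\sum_{l\le J}\big(1+|\gamma_{I_l(k)}|^2\big)+C\sum_{l<J}|\gamma_{I_l'(k)}|^2.
\]
Let $\Xi_k=|\gamma_{\{k\}}|^2+\sum_{l<J}|\gamma_{I_l'(k)}|^2$. The relation $\gamma_{I_{l+1}(k)}=2^{-1/2}(\gamma_{I_l(k)}+\gamma_{I_l'(k)})$ and the triangle inequality in $\ell^2$ give $\sum_l|\gamma_{I_l(k)}|^2\le C\Xi_k$. Since $J+1\le CM$, we obtain $\|\Theta\|_{\max}\le C(M+\Xi)$ with $\Xi=\max_k\Xi_k$.

The sets $\{k\},I_0'(k),\dots,I_{J-1}'(k)$ are disjoint, so $\Xi_k$ is chi-squared with $d(J+1)$ degrees of freedom. Hence $\E e^{\Xi_k/4}=(2N)^{d/2}$, and $\E(\Xi-M)_+\le4N(2N)^{d/2}e^{-M/4}$.
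\end{proof}

\begin{prop}\label{prop:Gauss}
The vector $X^1+G$ is close to a vector with independent $N(0,MI)$ entries.
\end{prop}

\begin{proof}
By~\eqref{eq:TV}, the total variation distance between $\bar q_0$ and $N(0,\frac12MI)$ is negligible. So it suffices to show that $X^0+G$ and $X^1+G$ are close.

By (H1) and Taylor's formula, $r(z)=\sum_az_{a_1}z_{a_2}z_{a_3}r_a(z)$. The functions $r_a$ are analytic, real on $\R^d$, and bounded by a constant $C_1$ on $\{|z|<5\}$. Define $q_{s,a}$ by $\hat q_{s,a}(t)=r_a(it)\hat q_s(t)$. Differentiating~\eqref{eq:qs}, we get
\begin{equation}\label{eq:flow}
\partial_sq_s=-M\sum_a\partial_{a_1}\partial_{a_2}\partial_{a_3}q_{s,a}.
\end{equation}
Lemma~\ref{lem:pos}, with $\omega=1\pm r_a/(2C_1)$, shows that the negative parts of $2C_1q_s\pm q_{s,a}$ are negligible in $L^1$. Hence there are functions $b_{s,a}$ with
\begin{equation}\label{eq:dom}
|b_{s,a}|\le2C_1\quad\text{and}\quad|q_{s,a}-b_{s,a}\bar q_s|_1\ \text{negligible},
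\end{equation}
uniformly in $s$.

Let $A\subset(\R^d)^N$ be closed. Fix a smooth nonincreasing function $\varphi$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. With distances measured in $\|\cdot\|_{\max}$, and $C_2$ to be chosen, put
\[
f_s(x)=\varphi\big(\dist(x,A)-sC_2M\big),\qquad I(s)=\int\tilde f_s(x)\prod_{j=1}^Nq_s(x_j)\,dx.
\]
Let $\varphi_s(x)=|\varphi'(\dist(x,A)-sC_2M)|$. Then $\partial_sf_s=C_2M\varphi_s$, and $|\nabla f_s|\le\varphi_s$ almost everywhere.

Differentiate $I$, use~\eqref{eq:flow}, and integrate by parts. Then replace $q_s$ by $\bar q_s$ and $q_{s,a}$ by $b_{s,a}\bar q_s$. The error is negligible, by~\eqref{eq:dom} and the bounds $|\partial_{j,a}\tilde f_s|\le C$ and $|q_s|_1^N\le C$. Thus, up to a negligible term,
\[
I'(s)=C_2M\,\E\varphi_s(X^s+G)+M\,\E\sum_{j,a}b_{s,a}(X_j^s)\,\partial_{j,a}\tilde f_s(X^s).
\]
Apply Lemma~\ref{lem:para} conditionally on $X^s$. For some constant $C_3$, the right-hand side is at least
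\[
\E\big[\{C_2M-C_3(M+\Xi)\}\,\varphi_s(X^s+G)\big].
\]
With $C_2=2C_3$, this is at least $-C_3|\varphi'|_\infty\E(\Xi-M)_+$. Hence $I(1)\ge I(0)-Ce^{-cM}$, and so
\[
\P(X^0+G\in A)\le\P\big(\dist(X^1+G,A)\le C_2M+1\big)+Ce^{-cM}.
\]
This holds for every closed $A$, with the same constants. By Strassen's theorem~\cite[Section~11.6]{Dudley}, there is a coupling in which the distance exceeds $C_2M+1$ with probability at most $Ce^{-cM}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KMT}]
The law of $(\xi_2,\dots,\xi_{N+1})$ under $u\,d\nu$ is the law of $(\xi_1,\dots,\xi_N)$ under $L^mu\,d\nu$, and $|L^mu-1|_1=|Q_{m,0}u|_1$ is negligible. By Propositions~\ref{prop:indep} and~\ref{prop:Gauss}, there is a coupling with a standard Brownian motion $B$ such that, outside an event of negligible probability,
\[
\delta\max_{1\le j\le N+1}\big|(U_{jm}-U_m)-(B(jm)-B(m))\big|\le CM.
\]
If $\pm z$ is a basis vector, $k\ge0$ and $1\le l\le m$, then
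\[
\int e^{\delta z\cdot(U_{k+l}-U_k)}u\,d\nu=\int L_z^lL_0^ku\,d\nu\le Ce^M.
\]
By Markov's inequality, $\P(\delta|U_{k+l}-U_k|>2\sqrt d\,M)\le Ce^{-M}$. The same is true for $B$. Apply this to the first block, and to the increment from the preceding multiple of $m$ to each time up to $n$. There are at most $n+1$ such increments, and $M\le C\log n$, so the theorem follows.
\end{proof}

\section{Convergence rates in the WIP}\label{sec:WIP}

We return to a nonuniformly expanding map $T$ with tails $\psi$. Constants may now depend on $T$, $\psi$ and $v$. For any Brownian motion $B$ and any $b>0$, there is a constant $C$ such that, with probability at least $1-n^{-1}$,
\begin{equation}\label{eq:mod}
|B(s)-B(s')|\le b|s-s'|+C\log n\quad\text{for all $s,s'\in[0,4n]$.}
\end{equation}
This follows from Gaussian tail bounds and a union bound over pairs of integers and over unit intervals.

\subsection{The induced map}

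Let $L$ be the transfer operator of $(F,\nu)$ and take $\cB=C^\eta(Y)$. For a function $w$ on $Y$ and $a\in\alpha$, put $\|w\|_a=\|w\circ(F|_a)^{-1}\|_\eta$. This norm is submultiplicative. We use three standard consequences of (i)--(iii); see~\cite{AD,KKM}. The first two are
\begin{equation}\label{eq:GM}
\|L(wu)\|_\eta\le C\|u\|_\eta\sum_a\nu(a)\|w\|_a,\qquad \Big\|L^ku-\int u\,d\nu\Big\|_\eta\le Ce^{-ck}\|u\|_\eta.
\end{equation}
The third is bounded distortion: conditionally on any cylinder of length $k$, the point $F^ky$ has a density whose $C^\eta$ norm is at most $C$.

Suppose that $U$ is vector-valued, with $\int U\,d\nu=0$ and $\sum_a\nu(a)\|U\|_a^2<\infty$. By~\eqref{eq:GM}, the function $\hat U=\sum_{k\ge1}L^kU$ satisfies $\|\hat U\|_\eta\le C\sum_a\nu(a)\|U\|_a$. The limiting covariance of $k^{-1/2}U_k$ is
\begin{equation}\label{eq:cov}
\Sigma_U=\int(U\otimes U+U\otimes\hat U+\hat U\otimes U)\,d\nu=\int w\otimes w\,d\nu,
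\end{equation}
where $w=U+\hat U-\hat U\circ F$ satisfies $Lw=0$. In particular, if $\Sigma_U=0$, then $U$ is the coboundary of a bounded function.

\begin{lemma}\label{lem:GM}
For each $K\ge1$ there are $\eps_1,C>0$ with the following property. Suppose that $\int U\,d\nu=0$, $K^{-1}I\le\Sigma_U\le KI$, $0<\delta\le\eps_1$, and
\[
\sum_a\nu(a)\|U\|_a^2\le K,\qquad\sum_a\nu(a)\|U\|_a^2\big(e^{\delta\|U\|_a}-1\big)\le\eps_1.
\]
Let $u$ be a probability density with $\|u\|_\eta\le K$, and let $n\ge2$. Then $(U_k)$ on $(Y,u\,d\nu)$ can be coupled with a standard Brownian motion $B_0$ so that
\[
\P\Big(\max_{k\le n}|U_k-\Sigma_U^{1/2}B_0(k)|>C\delta^{-1}\log n\Big)\le Cn^{-1}.
\]
\end{lemma}

\begin{proof}
We check the hypothesis of Theorem~\ref{thm:KMT} for $\tilde U=\Sigma_U^{-1/2}U$ and $\tilde\delta=\delta/(6\sqrt K)$. Expand the exponential to write $L_z=L+A_1+A_2+A_3$, where $A_1$ and $A_2$ are the terms of degree one and two in $z$. By~\eqref{eq:GM} and the inequality $\sum_{k\ge3}x^k/k!\le x^2(e^x-1)$, for $|z|<6$,
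\[
\|A_1\|\le C\delta|z|,\qquad\|A_2\|\le C\delta^2|z|^2,\qquad\|A_3\|\le C\eps_1\delta^2|z|^2.
\]
Since $L$ has a spectral gap, each operator $A$ in a fixed neighbourhood of $L$ has a simple eigenvalue $e^{\mathcal F(A)}$ near $1$, with eigenprojection $\Pi(A)$. The maps $\mathcal F$ and $\Pi$ are analytic with bounded derivatives, and $\|A^k-e^{k\mathcal F(A)}\Pi(A)\|\le Ce^{-ck}$. Put
\[
\ell_z(u)=\int\Pi(L_z)u\,d\nu,\qquad h_z=\Pi(L_z)1/\ell_z(1).
\]
For $\eps_1$ small, (H2) and (H3) hold with a uniform constant. The reality conditions hold because $L_z$ commutes with complex conjugation for real $z$.

Differentiating $\int L_z^k1\,d\nu=\int e^{\tilde\delta z\cdot\tilde U_k}\,d\nu$ twice at $0$ and letting $k\to\infty$ shows that the second order Taylor polynomial of $\mathcal F(L_z)$ is $\frac12\tilde\delta^2z\cdot z$. The function $\mathcal F(L+A_1+A_2)$ has the same Taylor polynomial. It differs from that polynomial by $O(\delta^3|z|^3)$, and from $\mathcal F(L_z)$ by $O(\eps_1\delta^2|z|^2)$. Hence $|r(z)|\le C\eps_1|z|^2$, and (H1) holds for $\eps_1$ small.
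\end{proof}

From now on, $U=(V,\tau-\bar\tau):Y\to\R^{d+1}$. This has mean zero, and $\|U\|_a\le C\tau(a)$ by (iv). Let $B$ be a Brownian motion with covariance $\Sigma_U$.

\begin{prop}\label{prop:induced}
For each $K\ge1$ there is a constant $C$ with the following property. Let $u$ be a probability density with $\|u\|_\eta\le K$, and let $n\ge2$, $R\ge1$ satisfy $\psi(R)\ge\log n$. Then $(U_k)$ on $(Y,u\,d\nu)$ can be coupled with $B$ so that
\[
\P\Big(\max_{k\le n}\big\{|U_k-B(k)|+\tau\circ F^k\big\}>CR\Big)\le C\big(n\,\nu(\tau>R)+n^{-1}\big).
\]
\end{prop}

\begin{proof}
We may assume that $n$, and hence $R$, is large. Admissibility gives $t^p\le Ce^{\psi(t)}$ and
\begin{equation}\label{eq:tail}
\int_{\{\tau>R\}}\tau^k\,d\nu\le CR^ke^{-\psi(R)}\ \ (k=1,2),\qquad Re^{-\psi(R)}\le Cn^{-1+1/p}.
\end{equation}
Outside an event of probability at most $K(n+1)\nu(\tau>R)$, we have $\tau\circ F^k\le R$ for all $k\le n$.

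Let $P$ be the orthogonal projection onto the range of $\Sigma_U$. By~\eqref{eq:cov}, the sums $U_k-PU_k$ are uniformly bounded. So we may assume $P\ne0$ and work in the range of $P$, where $\Sigma_U$ is invertible. Put
\[
U'=PU1_{\{\tau\le R\}}-\int_{\{\tau\le R\}}PU\,d\nu.
\]
By~\eqref{eq:tail}, the constant subtracted here is $O(Re^{-\psi(R)})=O(R/n)$. Hence $\max_{k\le n}|U_k-U_k'|\le CR$ outside the exceptional event. By~\eqref{eq:cov} and~\eqref{eq:tail},
\[
\|\Sigma_{U'}-\Sigma_U\|\le C\int_{\{\tau>R\}}\tau^2\,d\nu\le CR^2e^{-\psi(R)}\le CR^{2-p}.
\]
So $\Sigma_{U'}$ is uniformly invertible, and $\|\Sigma_{U'}^{1/2}-\Sigma_U^{1/2}\|\le CR^2e^{-\psi(R)}$.

Take $\delta=\kappa\psi(R)/R\le\kappa\psi(1)$, with $\kappa>0$ to be chosen. We have $\|U'\|_a\le C\min\{\tau(a),R\}$. The monotonicity of $\psi(t)$ and $\psi(t)/t$ then gives $\delta\|U'\|_a\le C\kappa\psi(\tau(a))$. Therefore
\[
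\sum_a\nu(a)\|U'\|_a^2\big(e^{\delta\|U'\|_a}-1\big)\le C\int\tau^2\big(e^{C\kappa\psi(\tau)}-1\big)\,d\nu.
\]
Since $\tau^2\le Ce^{2\psi(\tau)/p}$ and $\nu(\psi(\tau)>s)\le Ce^{-s}$, the integral tends to $0$ with $\kappa$, by dominated convergence. So we can fix $\kappa$, independently of $n$ and $R$, such that Lemma~\ref{lem:GM} applies to $U'$. Note that $\delta^{-1}\log n\le R/\kappa$.

Set $B=\Sigma_U^{1/2}B_0$. With probability $1-O(n^{-1})$ we have $\max_{k\le n}|B_0(k)|\le C\sqrt{n\log n}$. On that event, by~\eqref{eq:tail},
\[
\max_{k\le n}|\Sigma_{U'}^{1/2}B_0(k)-B(k)|\le CR\,n^{-1+1/p}\sqrt{n\log n}\le CR.\qedhere
\]
\end{proof}

\subsection{Passing from $F$ to $T$}

Write $B=(B',B'')\in\R^d\times\R$, and define
\[
X(s)=\bar\tau s+B''(s),\qquad S(t)=\inf\{s\ge0:X(s)=t\},\qquad Z(t)=B'(S(t)).
\]
By the strong Markov property, $(Z(k))_{k\in\Z^+}$ is a random walk with independent, identically distributed increments. The stopping time $S(1)$ has exponential tails, because $\P(S(1)>s)\le\P(X(s)<1)$. By the Cauchy--Schwarz inequality and the exponential martingale of $B'$, the vector $Z(1)$ has a finite exponential moment. By Wald's identities, $Z(1)$ has mean zero and covariance $\Sigma_V/\bar\tau$.

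We use the theorem of~\cite{KMT} and its multidimensional version~\cite{Zaitsev} for such walks. They give couplings with a Brownian motion $W'$ of the same covariance such that, respectively,
\begin{gather}
\P\Big(\max_{k\le n}|Z(k)-W'(k)|>C\log n\Big)\le Cn^{-1},\label{eq:iid}\\
Z(n)-W'(n)=O(\log n)\quad\text{almost surely.}\label{eq:iidas}
\end{gather}

\begin{lemma}\label{lem:time}
Let $y\in Y$ and $R\le n$. Suppose that $|U_k(y)-B(k)|+\tau(F^ky)\le R$ for all $k\le n$, and that $|B(s)-B(s')|\le\frac12|s-s'|+R$ for all $s,s'\in[0,4n]$. Then $|v_t(y)-Z(t)|\le(|v|_\infty+5)R$ for all integers $t\le n$.
\end{lemma}

\begin{proof}
Let $\tau_k$ and $V_k$ denote Birkhoff sums under $F$. Choose $k\le n$ with $\tau_k(y)\le t<\tau_{k+1}(y)$. Then $|v_t(y)-V_k(y)|\le|v|_\infty R$, $|V_k(y)-B'(k)|\le R$ and $|X(k)-t|\le2R$. Since $\bar\tau\ge1$, we have $X(4n)\ge2n-R\ge n$, so $S(t)\le4n$. Hence
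\[
2R\ge|X(k)-X(S(t))|\ge\tfrac12|k-S(t)|-R.
\]
It follows that $|k-S(t)|\le6R$, and so $|B'(k)-Z(t)|\le4R$.
\end{proof}

Recall that $\mu$ is the law of $T^\ell y$ when $(y,\ell)$ is drawn from the tower $\Delta=\{(y,\ell):0\le\ell<\tau(y)\}$ with the measure $\mu_\Delta=\bar\tau^{-1}\nu\times\text{counting}$. The point $y$ then has density $\tau/\bar\tau$.

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
Note that $\log n\le\psi(1)R$. We may assume that $R\le cn$ for a small constant $c$, since otherwise the result follows from $|v_k|\le k|v|_\infty$ and~\eqref{eq:mod}.

Draw $(y,\ell)$ from $\mu_\Delta$. The point $Fy$ has density $u=L\tau/\bar\tau$, which lies in $C^\eta$ by~\eqref{eq:GM}. For all $k$ we have $|v_k(T^\ell y)-v_k(Fy)|\le2|v|_\infty\tau(y)$. Moreover,
\[
\P(\tau(y)>R)\le n\,\nu(\tau>R)+\int_{\{\tau>n\}}\tau\,d\nu\le n\,\nu(\tau>R)+Cn^{-1}.
\]
Apply Proposition~\ref{prop:induced} to the orbit of $Fy$. Then use~\eqref{eq:mod}, Lemma~\ref{lem:time} with $CR$ in place of $R$, and~\eqref{eq:iid}. This gives the required inequality with $W'$ in place of $W$. Taking $R=n^{1/2}/\log n$ shows that $W_n$ converges weakly to $W'$, so $\Sigma=\Sigma_V/\bar\tau$.
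\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Combine Theorem~\ref{thm:coupling} with~\eqref{eq:mod}, which controls non-integer times, and use Brownian scaling. Whenever $\psi(R)\ge\log n$, we obtain
\begin{equation}\label{eq:pi}
\pi_1(W_n,W)\le C\big(Rn^{-1/2}+n\,\nu(\tau>R)\big).
\end{equation}

(a) We have $R_n^{p+1}\le CR_ne^{\psi(R_n)}=Cn^{3/2}$, so $R_n=o(n^{1/2})$. Hence $\psi(R_n)\ge\log n$ for large $n$, and we can take $R=R_n$ in~\eqref{eq:pi}.

(b) By Markov's inequality, $T$ has tails $\psi(t)=p\log(et)$. Moreover $\nu(\tau>t)=o(t^{-p})$. Take $R=\kappa n^{3/(2p+2)}$, which is allowed for large $n$ because $3p>2p+2$. Then~\eqref{eq:pi} gives $\limsup_nn^{(p-2)/(2p+2)}\pi_1(W_n,W)\le C\kappa$. Now let $\kappa\to0$.
\end{proof}

\section{The almost sure invariance principle}\label{sec:ASIP}

\begin{proof}[Proof of Theorem~\ref{thm:ASIP}]
Put $R(n)=(3\kappa^{-1}\log n)^{1/\beta}$. With $R=R(n)$, the probability in Proposition~\ref{prop:induced} is $O(n^{-1})$. As in~\cite{KMT}, we use the times $n_j=2^{2^j}$, along which $R(n_{j+1})=2^{1/\beta}R(n_j)$. Draw $(y,\ell)$ from $\mu_\Delta$.

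For $k\le n_{j+1}-n_j$, let $U_k^j$ be the value of $U_k\circ F^{n_j}$ at a fixed reference point of the $n_{j+1}$-cylinder containing $y$. By (ii) and (iv),
\[
|U_k^j-U_k(F^{n_j}y)|\le C\sum_{n_j\le i<n_{j+1}}\tau(F^iy)\lambda^{-\eta(n_{j+1}-i)}\le C\max_{n_j\le i<n_{j+1}}\tau(F^iy).
\]
Condition on the $n_j$-cylinder containing $y$. The density $\tau/\bar\tau$ is constant there, so by bounded distortion Proposition~\ref{prop:induced} applies to $F^{n_j}y$, with uniform constants. It yields a Brownian motion $B^j$ with covariance $\Sigma_U$ such that, outside an event of conditional probability $O(n_{j+1}^{-1})$,
\[
|U_k^j-B^j(k)|+\tau(F^{n_j+k}y)\le CR(n_{j+1})\quad\text{for all $k<n_{j+1}-n_j$.}
\]
This event is determined by $B^j$ and the $n_{j+1}$-cylinder. We can therefore realize $B^j$ as a function of that cylinder and of a new independent uniform variable. The conditional law of $B^j$, given the $n_j$-cylinder and the earlier uniform variables, does not depend on them. Hence $B^0,B^1,\dots$ are independent.

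Let $B$ be the Brownian motion whose increments on $[n_j,n_{j+1}]$ are those of $B^j$, with an independent piece on $[0,n_0]$. The last step of the $j$th block contributes $O(R(n_{j+1}))$ almost surely, by the bound on $\tau$ and by~\eqref{eq:mod}. Apply the Borel--Cantelli lemma and sum the geometrically growing errors. Almost surely,
\[
\max_{k\le n}\big\{|U_k(y)-B(k)|+\tau(F^ky)\big\}=O(R(n)).
\]
Almost surely,~\eqref{eq:mod} holds for all large powers $n$ of $2$. So Lemma~\ref{lem:time} gives $v_n(y)-Z(n)=O(R(n))$. Since $v_n(T^\ell y)-v_n(y)$ is bounded in $n$, the theorem follows from~\eqref{eq:iidas}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(a) Choose a unit vector $e$ with $\sigma^2=e\cdot\Sigma e>0$. Put
\[
b=|v|_\infty+1,\qquad l=\frac{\sigma^2}{2b^2}\log n,\qquad\eps=\frac{l}{2\sqrt n}.
\]
The process $W_n$ always lies in the closed set $A$ of paths with Lipschitz constant at most $|v|_\infty\sqrt n$. If $W\in A^\eps$, then the increments of $e\cdot W$ over $[n/l]$ disjoint intervals of length $l/n$ are all at most $bl/\sqrt n$ in absolute value. These increments are independent, and each exceeds this bound with probability at least $ce^{-b^2l/\sigma^2}=cn^{-1/2}$. Hence $\P(W\in A^\eps)\le(1-cn^{-1/2})^{[n/l]}\to0$. So $\pi_1(W_n,W)\ge\eps$ for large $n$.

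(b) The upper bound is Theorem~\ref{thm:upper}(a). Since $V$ is unbounded, it is not the coboundary of a bounded function, so $\Sigma=\Sigma_V/\bar\tau\ne0$. Write $R=R_n$ and $\eps_n=Rn^{-1/2}=ne^{-\psi(R)}\to0$. By part (a), we may assume that $R\ge K\log n$ for a large constant $K$.

Let $Y_R=\{R<\tau\le n/2\}$. As $e^{-\psi(n/2)}\le(2R/n)^pe^{-\psi(R)}$, we have $\nu(Y_R)\asymp e^{-\psi(R)}$. On $(\Delta,\mu_\Delta)$, let $\mathcal N$ count the times $0\le j<n/2$ at which the orbit under the tower map lies in $Y_R\times\{0\}$. By invariance, $\E\mathcal N\asymp\eps_n$. By invariance and bounded distortion,
\[
\E\binom{\mathcal N}{2}\le n\sum_{k=1}^n\nu(Y_R\cap F^{-k}Y_R)\le C\eps_n^2.
\]
Hence $\P(\mathcal N\ge1)\ge\E\mathcal N-\E\binom{\mathcal N}2\ge c\eps_n$ for large $n$.

If $\mathcal N\ge1$, then $W_n$ lies in the closed set
\[
A=\big\{f:|f(t)-f(s)|\ge b\sqrt n\,|t-s|\text{ for some $s,t$ with }|t-s|\ge R/n\big\}.
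\]
If $W\in A^{b\eps_n/4}$, then the Brownian motion $\sqrt n\,W(\cdot/n)$ has an increment of size at least $bl/2$ over an interval of some length $l\ge R$. For $K$ large, this contradicts~\eqref{eq:mod} with slope $b/4$. Thus $\P(W\in A^{b\eps_n/4})\le n^{-1}$, while $\P(W_n\in A)\ge c\eps_n$. Since $n^{-1}=o(\eps_n)$, we obtain $\pi_1(W_n,W)\ge c\eps_n$ with a smaller $c$.
\end{proof}

\begin{rmk}
Part (a) also shows that the error $O(\log n)$ in Theorem~\ref{thm:ASIP} cannot be replaced by $o(\log n)$ when $\Sigma\ne0$. Otherwise the distance between $W_n$ and the rescaled Brownian motion would be $o(n^{-1/2}\log n)$ in probability, contradicting $\P(W\in A^\eps)\to0$.
\end{rmk}

\section{Nonuniformly hyperbolic transformations}\label{sec:NUH}

We use the notion of~\cite[Definition~6.1]{AM}. An ergodic measure-preserving map $T$ of $(\Lambda,\mu)$ is \emph{nonuniformly hyperbolic} if it has a common measure-preserving extension $f$ with some nonuniformly expanding map $\bar f$, with semiconjugacies $\pi$ and $\bar\pi$, such that the following holds. For every H\"older $v$ there are a H\"older function $\bar v$ and a bounded function $w$ with
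\[
v\circ\pi=\bar v\circ\bar\pi+w\circ f-w.
\]
The order and the tails of $T$ are defined to be those of $\bar f$. Young towers with exponential tails are of this type~\cite[Section~5]{KKM}. So are towers with polynomial tails that contract exponentially along stable leaves~\cite[Remark~6.2]{AM}. We do not treat towers with slower contraction.

\begin{thm}\label{thm:NUH}
Theorems~\ref{thm:upper}, \ref{thm:lower}(a), \ref{thm:coupling} and~\ref{thm:ASIP} hold for nonuniformly hyperbolic transformations.
\end{thm}

\begin{proof}
On the common extension, the Birkhoff sums of $v$ and $\bar v$ differ by at most $2|w|_\infty$. So Theorems~\ref{thm:coupling} and~\ref{thm:ASIP} for $\bar v$ imply the same statements for $v$. Theorem~\ref{thm:upper} follows as before. The proof of Theorem~\ref{thm:lower}(a) used only that $v$ is bounded.
\end{proof}

\section{Examples}\label{sec:ex}

Uniformly expanding maps, such as the doubling map and the Gauss map, have exponential tails. So do Axiom~A diffeomorphisms, planar periodic dispersing billiard maps, Collet--Eckmann unimodal maps and H\'enon-like attractors; see~\cite{Young98} and the references in~\cite[Section~7]{AM}. For all of these, and every mean zero H\"older observable $v:\Lambda\to\R^d$ with $\Sigma\ne0$,
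\[
\pi_1(W_n,W)\asymp n^{-1/2}\log n,
\]
and the ASIP holds with error $O(\log n)$. Viana maps have tails $O(e^{-\kappa\sqrt t})$ by~\cite{Gouezel06}. This gives the rate $O(n^{-1/2}(\log n)^2)$ in the WIP and the error $O((\log n)^2)$ in the ASIP.

For the map~\eqref{eq:LSV}, the first return time to $Y=[\frac12,1]$ satisfies $\nu(\tau>t)\asymp t^{-1/\gamma}$. Hence
\[
\pi_1(W_n,W)=O\big(n^{-(1-2\gamma)/(2+2\gamma)}\big)
\]
for all mean zero H\"older observables. An excursion from $Y$ spends a bounded time outside any given neighbourhood of $0$, so $V/\tau\to v(0)$ uniformly as $\tau\to\infty$. By Theorem~\ref{thm:lower}(b), the rate is exact when $v(0)\ne0$. These maps have order $p$ for every $p<1/\gamma$, so the exponent in Theorem~\ref{thm:upper}(b) cannot be increased for any $p>2$.

Finally, let $\psi$ be any admissible function. Take a Bernoulli shift $F$ and a function $\tau$ of the first symbol with $\nu(\tau>t)\asymp e^{-\psi(t)}$. This is possible because $\psi(t+1)-\psi(t)\le\psi(1)$. Let $T$ be the corresponding tower map, with the symbolic metric on each level and distance $1$ between levels. The observable $v=1_Y-1/\bar\tau$ is Lipschitz with mean zero, and $V=1-\tau/\bar\tau$. Theorem~\ref{thm:lower}(b) applies, so Theorem~\ref{thm:upper}(a) is sharp for every admissible $\psi$.

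\end{document}
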